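\documentclass{amsart}
\usepackage[pdfencoding=auto,hidelinks]{hyperref}
\usepackage{bm}
\usepackage{mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tr}{\mathsf{T}}
\title[The number of nonzero finite multiple zeta values]{Multiple harmonic sums modulo primes and the number of nonzero finite multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}
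\begin{document}
\begin{abstract}
 We prove that, for infinitely many $w$, at least $2^w/(200w^{3/2}\log w)$ of the $2^{w-1}$ finite multiple zeta values of weight $w$ are nonzero, and even irrational.
 This is best possible up to a polynomial factor.
 With a larger power of $w$ in the denominator, such a weight occurs in every interval $(X,3X]$ with $X$ large,
 and a corresponding count holds for multiple harmonic sums modulo most individual primes.
\end{abstract}
\maketitle

\section{Introduction}
By an \emph{index} we mean a tuple $\bm{k}=(k_1,\dots,k_r)$ of $r\ge0$ positive integers; its \emph{weight} is $\wt(\bm{k})=k_1+\dots+k_r$.
For a prime $p$, the \emph{multiple harmonic sum}
\[
 \zeta_{<p}(\bm{k})=\sum_{0<n_1<\dots<n_r<p}\frac{1}{n_1^{k_1}\dotsm n_r^{k_r}},\qquad\zeta_{<p}(\emptyset)=1,
\]
can be reduced modulo $p$.
Kaneko and Zagier~\cite{KZ} collect these residues into the \emph{finite multiple zeta value}
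\[
 \zeta_{\A}(\bm{k})=(\zeta_{<p}(\bm{k})\bmod p)_p\in\A=\prod_p\F_p\Big/\bigoplus_p\F_p.
\]
The ring $\A$ contains $\Q$, and we call its other elements \emph{irrational}.

This paper asks how many of these values are nonzero.
Let $I_w$ be the set of indices of weight $w$, so that $\#I_w=2^{w-1}$ for $w\ge1$, and put
\begin{align*}
 \nu(w)&=\#\{\bm{k}\in I_w\mid\zeta_{\A}(\bm{k})\notin\Q\},\\
 \nu_p(w)&=\#\{\bm{k}\in I_w\mid\zeta_{<p}(\bm{k})\not\equiv0\bmod p\}.
\end{align*}

\begin{ex}
 The value $\zeta_{\A}(\bm{k})$ of a nonempty index vanishes if all entries of $\bm{k}$ are equal, if $\bm{k}$ is a palindrome of odd weight, or if $\wt(\bm{k})\in\{1,2,4\}$.
 In weight $3$, only $\zeta_{\A}(1,2)=-\zeta_{\A}(2,1)=(B_{p-3}\bmod p)_p$ remains, where $B_n$ is the $n$-th Bernoulli number (see \cite{H,Zh}).
\end{ex}

Our main theorem shows that the trivial bound $\nu(w)\le2^{w-1}$ is repeatedly attained up to a polynomial factor:
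\begin{thm}[Main Theorem]\label{thm:main}
 The following statements hold.
 \begin{enumerate}
  \item For infinitely many $w$, we have
   \[
    \nu(w)\ge\frac{2^w}{200\,w^{3/2}\log w}.
   \]
  \item For every sufficiently large integer $X$, there is a weight $w\in(X,3X]$ with $\nu(w)\ge2^w/w^7$.
  \item For every sufficiently large integer $X$, the primes $p$ such that $\nu_p(w)<2^w/w^{11}$ for all $w\in(X,3X]$ form a set of upper density at most $1/X$.
 \end{enumerate}
\end{thm}

Here the \emph{upper density} of a set $\PP$ of primes is
\[
 \delta(\PP)=\limsup_{x\to\infty}\frac{\#\{p\in\PP\mid p\le x\}}{x/\log x}.
\]

Part (1) determines the exponential growth rate of the number of nonzero values:
\begin{cor}
 We have
 \[
  \limsup_{w\to\infty}\bigl(\#\{\bm{k}\in I_w\mid\zeta_{\A}(\bm{k})\ne0\}\bigr)^{1/w}=2.
 \]
\end{cor}

\begin{rem}
 Zagier's dimension conjecture (see \cite{KZ,Se2}) predicts that the values of weight $w$ span a space of dimension $O(1.33^w)$.
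 One therefore cannot expect to obtain Theorem~\ref{thm:main} from a lower bound for that dimension.
\end{rem}

Instead, we bound from below the dimensions spanned by many small sets of values.
As in \cite{HMS}, put $\bm{k}^{\rightarrow}=(k_1,\dots,k_r,1)$ and, if $\bm{k}\ne\emptyset$, put $\bm{k}^{\uparrow}=(k_1,\dots,k_{r-1},k_r+1)$.
Each nonempty index arises in exactly one of these ways from exactly one $\bm{k}$, which we call its \emph{parent}.
A \emph{tree} is a finite nonempty set of indices that is closed under taking parents.
The \emph{joins} of $\bm{u}=(u_1,\dots,u_r)$ and $\bm{v}=(v_1,\dots,v_s)$ are the indices
\begin{align*}
 \bm{u}\cdot\bm{v}&=(u_1,\dots,u_r,v_s,\dots,v_1),\\
 \bm{u}\oplus\bm{v}&=(u_1,\dots,u_{r-1},u_r+v_s,v_{s-1},\dots,v_1),
\end{align*}
the second of which is defined only if $r,s\ge1$.
For an infinite set $\PP$ of primes, let $\zeta_{\PP}(\bm{k})$ be the image of $\zeta_{\A}(\bm{k})$ in the $\Q$-algebra $\A_{\PP}=\prod_{p\in\PP}\F_p/\bigoplus_{p\in\PP}\F_p$.

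\begin{thm}\label{thm:tree}
 Let $N\ge5$ and $1\le K\le W$ be integers.
 Let $U$ and $V$ be trees with $N$ elements each, all of weight at most $W$ and with entries at most $K$.
 Let $\PP$ be a set of primes with $\delta(\PP)>0$.
 Then the values $\zeta_{\PP}(\bm{k})$, where $\bm{k}$ runs over the joins of all $\bm{u}\in U$ and $\bm{v}\in V$, span a $\Q$-vector space of dimension at least
 \[
  \sqrt{\frac{\delta(\PP)(N-3)}{44K\log(eW/K)}}.
 \]
\end{thm}

\begin{ex}
 Let $u_1,u_2,\dotsc$ and $v_1,v_2,\dotsc$ be arbitrary bounded sequences of positive integers.
 Then the finite multiple zeta values of the joins of $(u_1,\dots,u_{r-1},a)$ and $(v_1,\dots,v_{s-1},b)$,
 where $1\le r,s\le n$, $1\le a\le u_r$, and $1\le b\le v_s$, together with the joins in which one or both indices are replaced by $\emptyset$,
 span a space of dimension $\gg\sqrt{n/\log n}$.
 At the other extreme, if $U=V$ consists of all indices of weight at most $W$, the bound is $\gg2^{W/2}/\sqrt{W}$.
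\end{ex}

Until recently, the existence of a single nonzero finite multiple zeta value of positive weight was known only conditionally (see \cite{Se1}).
Matsusaka~\cite[Theorem~1.1]{M} proved that $\zeta_{\A}(1,2)$ or $\zeta_{\A}(1,4)$ is nonzero,
and deduced in \cite[Corollary~1.2]{M} that for each $X\ge3$ at least one value of weight in $(X,2X]$ is nonzero.
This is the work closest to ours, and we take from it a central idea:
a Gram matrix of multiple harmonic sums has rank at most about $p$ modulo $p$, which forces a rational determinant to be highly divisible.
For the use of Hankel determinants with real zeta values, due to Zudilin and to Fauzan, see \cite{Zu} and the account in \cite{FLSZ}.

Hirose, Murahara, and Saito~\cite{HMS} evaluated a determinant attached to the tree of all indices of bounded weight by differentiating multiple polylogarithms.
We use the same differential equations for arbitrary trees, and replace the exact evaluation by a rank estimate in the manner of Shidlovskii's lemma~\cite[Chapter~3]{Sh}.
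The logarithmic bound for denominators in Lemma~\ref{lem:denominator} is of the kind used by Fischler~\cite{F}.

We do not prove that a positive proportion of the values are nonzero, nor a bound in every weight, nor the nonvanishing of any prescribed value.
In particular, the conjecture of Kaneko and Zagier relating finite and real multiple zeta values is not settled here.

\section{Proof of the main theorem}
We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:tree}, and prove the latter in the remaining subsections.

\subsection{Reduction to Theorem~\ref{thm:tree}}
Fix integers $X\ge1$ and $h\ge0$.
For $\bm{k}\in I_X$, consider the tree formed by $\bm{k}$, its ancestors, and its descendants of weight at most $X+h$.
It has $m_i=\max\{1,2^{i-X}\}$ elements of weight $i$ for $0\le i\le X+h$.
Let $U$ and $V$ be two such trees, obtained from two independent, uniformly distributed elements of $I_X$.
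Put
\[
 N=X+2^{h+1}-1,\qquad W=X+h,\qquad K=\lceil\log_2X\rceil+4+h.
\]
Then $\#U=\#V=N$, and $K\log(eW/K)\le K\log W$.

\begin{lem}\label{lem:random}
 The random trees $U$ and $V$ have the following properties.
 \begin{enumerate}
  \item With probability at least $7/8$, all entries of all indices in $U\cup V$ are at most $K$.
  \item Let $\B$ be a set of indices and put $\rho(w)=\#(\B\cap I_w)/2^{w-1}$.
   For $0\le i,j\le W$ with $i+j\ge1$, count the joins of $\bm{u}\in U\cap I_i$ and $\bm{v}\in V\cap I_j$ that lie in $\B$.
   The expectation of this number is $2m_im_j\rho(i+j)$ if $ij\ne0$, and $m_im_j\rho(i+j)$ if $ij=0$.
 \end{enumerate}
\end{lem}

\begin{proof}
 \begin{enumerate}
  \item An element of $I_X$ is obtained by placing a comma or a plus sign in each of the $X-1$ gaps between $X$ ones.
   An entry larger than $K-h$ requires $K-h$ consecutive plus signs, which occur with probability at most $X2^{-(K-h)}\le1/16$.
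   If there is no such entry, then all entries in the resulting tree are at most $K$.
  \item Each pair in $I_i\times I_j$ belongs to $U\times V$ with probability $m_im_j/(\#I_i\,\#I_j)$.
   Each index in $I_{i+j}$ is a join of exactly one such pair, in exactly one way:
   it has the form $\bm{u}\cdot\bm{v}$ if $i$ is one of its partial sums, and the form $\bm{u}\oplus\bm{v}$ otherwise.
   It remains to note that $\#I_i\,\#I_j$ equals $2^{i+j-2}$ if $ij\ne0$ and $2^{i+j-1}$ if $ij=0$.\qedhere
 \end{enumerate}
\end{proof}

Call a join of $\bm{u}\in U$ and $\bm{v}\in V$ \emph{inner} if $\wt(\bm{u}),\wt(\bm{v})\le X$, and \emph{outer} otherwise.
There are at most $2(X+1)^2$ inner joins, and $\emptyset$ is one of them.
If $h\le X/2$, then the outer joins have weights in $(X,3X]$,
and by Lemma~\ref{lem:random}~(2) the expected number of them in $\B$ is at most
\begin{equation}\label{eq:outer}
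 2N^2\max_{X<w\le3X}\rho(w).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:tree}]
 In each part, $X$ is large and $h=O(\log X)$.
 Thus $N\ge5$, $K\le W$, $h\le X/2$, and $K\log W=O((\log X)^2)$.

 (1) Let $\B$ be the set of indices $\bm{k}$ with $\zeta_{\A}(\bm{k})\notin\Q$, and take $h=0$.
 By Lemma~\ref{lem:random}~(2), the expected number of joins in $\B$ is at most $2\sum_{w=1}^{2X}w\rho(w)$.
 By Markov's inequality and Lemma~\ref{lem:random}~(1), we can choose $U$ and $V$ with entries at most $K$ for which the actual number is at most twice this bound.
 The values of the other joins lie in $\Q$.
 Theorem~\ref{thm:tree}, applied to the set of all primes, gives
 \[
  1+4\sum_{w=1}^{2X}w\rho(w)\ge\sqrt{\frac{X-2}{44K\log X}}=\Biggl(\sqrt{\frac{\log2}{44}}+o(1)\Biggr)\frac{\sqrt{X}}{\log X}.
 \]
 As $(\log2)/44>1/64$, we obtain
 \begin{equation}\label{eq:sum}
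  \sum_{w=1}^{2X}\frac{w\,\nu(w)}{2^{w-1}}\ge\frac{\sqrt{X}}{32\log X}
 \end{equation}
 for all large $X$.
 If the inequality in (1) failed for all large $w$, the left-hand side of \eqref{eq:sum} would be at most
 \[
  O(1)+\sum_{w=2}^{2X}\frac{1}{100\sqrt{w}\log w}=\biggl(\frac{\sqrt{2}}{50}+o(1)\biggr)\frac{\sqrt{X}}{\log X}.
 \]
 This is impossible because $\sqrt{2}/50<1/32$.

 (2) Keep the same $\B$, and let $h$ be the least integer with $2^h\ge X^4(\log X)^3$, so that $N\asymp X^4(\log X)^3$.
 Choosing $U$ and $V$ as in (1), but using \eqref{eq:outer}, we obtain
 \[
  2(X+1)^2+4N^2\max_{X<w\le3X}\rho(w)\ge\sqrt{\frac{N-3}{44K\log W}}\gg X^2(\log X)^{1/2}.
 \]
 Hence some $w\in(X,3X]$ satisfies $\rho(w)\ge X^2/N^2\ge2/X^7$, and then $\nu(w)\ge2^w/w^7$.

 (3) Let $\PP$ be the set of primes in question; we may assume that $\delta(\PP)>0$.
 Let $h$ be the least integer with $2^h\ge X^{21/4}$, so that $N\asymp X^{21/4}$.
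 Say that $(U,V)$ \emph{suits} $p$ if all entries in $U\cup V$ are at most $K$ and $\zeta_{<p}(\bm{k})\equiv0\pmod p$ for all outer joins $\bm{k}$.
 Given $p\in\PP$, take for $\B$ the set of indices with $\zeta_{<p}(\bm{k})\not\equiv0\pmod p$.
 Then \eqref{eq:outer} is at most $4N^2/X^{11}\le1/8$, so $(U,V)$ suits $p$ with probability at least $3/4$.

 There are only finitely many pairs $(U,V)$.
 By averaging, one of them suits all primes in a set $\PP'\subset\PP$ with $\delta(\PP')\ge\frac34\delta(\PP)$.
 For this pair, only inner joins can have nonzero values in $\A_{\PP'}$.
 Theorem~\ref{thm:tree} therefore yields
 \[
  \frac{\delta(\PP')(N-3)}{44K\log W}\le4(X+1)^4.
 \]
 Thus $\delta(\PP)\ll X^{-5/4}(\log X)^2$, and so $\delta(\PP)\le1/X$ for large $X$.
\end{proof}

\subsection{Products of truncated multiple polylogarithms}
From now on, $U$, $V$, $N$, $K$, and $W$ are fixed as in Theorem~\ref{thm:tree}, and we put $\sigma=K\log(eW/K)\ge1$.
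We use the multiple polylogarithms
\[
 \Li_{\bm{k}}=\sum_{0<n_1<\dots<n_r}\frac{z^{n_r}}{n_1^{k_1}\dotsm n_r^{k_r}}\in\Q[[z]],\qquad\Li_{\emptyset}=1,
\]
which satisfy $\Li_{\bm{k}^{\uparrow}}'=\Li_{\bm{k}}/z$ and $\Li_{\bm{k}^{\rightarrow}}'=\Li_{\bm{k}}/(1-z)$.
Form the column vectors
\[
 L=(\Li_{\bm{u}})_{\bm{u}\in U}=\sum_{m\ge0}a_mz^m,\qquad M=(\Li_{\bm{v}})_{\bm{v}\in V}=\sum_{m\ge0}b_mz^m,
\]
where $a_m\in\Q^U$ and $b_m\in\Q^V$.
We denote the standard basis vectors of both spaces by $e_{\bm{k}}$; thus $a_0=e_{\emptyset}$ and $b_0=e_{\emptyset}$.

Define endomorphisms $A_0,A_1$ of $\Q^U$ by $A_0e_{\bm{u}}=e_{\bm{u}^{\uparrow}}$ and $A_1e_{\bm{u}}=e_{\bm{u}^{\rightarrow}}$,
with the convention that $A_0e_{\emptyset}=0$ and that $e_{\bm{k}}=0$ for $\bm{k}\notin U$.
Define endomorphisms $B_0,B_1$ of $\Q^V$ in the same way.
Then
\begin{equation}\label{eq:ode}
 L'=\biggl(\frac{A_0}{z}+\frac{A_1}{1-z}\biggr)L,\qquad M'=\biggl(\frac{B_0}{z}+\frac{B_1}{1-z}\biggr)M.
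\end{equation}

For a $U\times V$ matrix $Y$, put $T_iY=A_iY+YB_i^{\tr}$ for $i=0,1$.
We call $\wt(\bm{u})+\wt(\bm{v})$ the \emph{level} of the $(\bm{u},\bm{v})$ entry.
An entry of $T_iY$ of level $w$ is a sum of at most two entries of $Y$ of level $w-1$.
Since the entries of our indices are at most $K$, we have $A_0^K=0$ and $B_0^K=0$, and hence
\begin{equation}\label{eq:inverse}
 (t-T_0)^{-1}=\sum_{j=0}^{2K-2}\frac{T_0^j}{t^{j+1}}\qquad(t\ge1).
\end{equation}

\begin{defn}
 Let $R$ and $S$ be arbitrary $U\times V$ matrices over $\Q$, and put $\alpha=A_1Se_{\emptyset}$ and $\beta=B_1S^{\tr}e_{\emptyset}$.
 Define matrices $c_t=c_t(R,S)$ by $c_0=R$ and
 \begin{equation}\label{eq:rec}
  (t-T_0)c_t=T_1\Biggl(S+\sum_{l=0}^{t-1}c_l\Biggr)-\sum_{l=0}^{t}(\alpha b_l^{\tr}+a_l\beta^{\tr})\qquad(t\ge1).
 \end{equation}
 For $n\ge1$, let $G_n(R,S)$ be the $2Nn\times Nn$ block matrix
 \[
  G_n(R,S)=(c_{i-j})_{n\le i<3n,\;0\le j<n}.
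 \]
\end{defn}

The entries of $c_t$ are linear forms in the entries of $R$ and $S$.
By \eqref{eq:inverse}, their coefficients are $p$-integral for every prime $p>t$.

The reason for this definition is the following special case.
For a prime $p$, put
\[
 R_p=\sum_{\substack{0\le m,m'<p\\m+m'=p}}a_mb_{m'}^{\tr},\qquad S_p=\sum_{\substack{m,m'\ge0\\m+m'<p}}a_mb_{m'}^{\tr}.
\]
Replacing each summation variable $n_j$ attached to $\bm{v}$ by $p-n_j$, we find
\begin{equation}\label{eq:joins}
 \begin{aligned}
  (R_p)_{\bm{u},\bm{v}}&\equiv(-1)^{\wt(\bm{v})}\zeta_{<p}(\bm{u}\oplus\bm{v})\pmod p,\\
  (S_p)_{\bm{u},\bm{v}}&\equiv(-1)^{\wt(\bm{v})}\zeta_{<p}(\bm{u}\cdot\bm{v})\pmod p.
 \end{aligned}
\end{equation}
The first congruence is for nonempty $\bm{u}$ and $\bm{v}$; the other entries of $R_p$ are zero.

\begin{lem}\label{lem:modp}
 If $p>3n$, then the reduction of $G_n(R_p,S_p)$ modulo $p$ has rank at most $p+n$.
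\end{lem}

\begin{proof}
 Let $\bar{a}_m=a_m$ and $\bar{b}_m=b_m$ for $0\le m<p$, and let both be zero for all other $m\in\Z$.
 Put $\bar{L}=\sum_m\bar{a}_mz^m$ and $\bar{M}=\sum_m\bar{b}_mz^m$;
 modulo $p$, their entries are the finite multiple polylogarithms of \cite{SS}.
 For $S=S_p$, we have $\alpha=A_1\bar{L}(1)$ and $\beta=B_1\bar{M}(1)$.
 Equation~\eqref{eq:ode} says that $ma_m=A_0a_m+A_1\sum_{l<m}a_l$.
 Multiplying by $z^m$ and summing over $m<p$, we get
 \[
  z\bar{L}'=A_0\bar{L}+\frac{zA_1\bar{L}-z^p\alpha}{1-z},
 \]
 and likewise for $\bar{M}$.
 Hence $H=\bar{L}\bar{M}^{\tr}=\sum_mH_mz^m$ satisfies
 \[
  zH'=T_0H+\frac{zT_1H-z^p(\alpha\bar{M}^{\tr}+\bar{L}\beta^{\tr})}{1-z}.
 \]
 We have $H_p=R_p$ and $\sum_{m<p}H_m=S_p$.
 For $1\le t<p$, the coefficient of $z^{p+t}$ in the last equation gives
 \[
  (p+t-T_0)H_{p+t}=T_1\Biggl(S_p+\sum_{l=0}^{t-1}H_{p+l}\Biggr)-\sum_{l=0}^{t}(\alpha b_l^{\tr}+a_l\beta^{\tr}).
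 \]
 Modulo $p$, this is the recurrence \eqref{eq:rec}.
 As $t-T_0$ is invertible modulo $p$, it follows that $c_t(R_p,S_p)\equiv H_{p+t}\pmod p$ for $0\le t<p$.
 For $n\le i<3n$ and $0\le j<n$, we thus have
 \[
  c_{i-j}(R_p,S_p)\equiv\sum_{-n<m\le p}\bar{a}_{m+i}\bar{b}_{p-m-j}^{\tr}\pmod p.
 \]
 This writes $G_n(R_p,S_p)$ modulo $p$ as a sum of $p+n$ matrices of rank at most one.
\end{proof}

\subsection{Estimates for \texorpdfstring{$c_t$}{c\_t}}
\begin{lem}\label{lem:size}
 If all entries of $R$ and $S$ have absolute value at most $\Xi$, then all entries of all $c_t$ have absolute value at most $4^{2W+2}\Xi$.
\end{lem}

\begin{proof}
 The entries of $a_l$ and $b_l$ lie in $[0,1]$, since for $l\ge1$ they are at most $l^{-1}\prod_{m=1}^{l-1}(1+1/m)=1$.
 Let $\mu_w$ be the supremum over $t\ge0$ of the absolute values of the entries of $c_t$ of level at most $w$, and let $\mu_{-1}=0$.
 By \eqref{eq:rec}, for $t\ge1$ an entry of $tc_t$ of level at most $w$ has absolute value at most
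 \[
  2\mu_{w-1}+2(\Xi+t\mu_{w-1})+2(t+1)\Xi.
 \]
 Thus $\mu_w\le4\mu_{w-1}+6\Xi$, so that $\mu_w\le2\cdot4^{w+1}\Xi$.
 All levels are at most $2W$.
\end{proof}

Let $\Delta_n$ be the least common multiple of all products of at most $3W$ integers from $[1,3n]$ in which no integer is used more than $3K$ times.

\begin{lem}\label{lem:denominator}
 If $R$ and $S$ have integer entries, then so does $\Delta_nG_n(R,S)$.
 Moreover, $\log\Delta_n\le(9\sigma+o(1))n$ as $n\to\infty$.
\end{lem}

\begin{proof}
 We claim that an entry of $c_t$ of level $w$ is a $\Z$-linear combination of fractions $1/(t_1\dotsm t_s)$,
 where $0\le s\le w+1$, $1\le t_i\le t$, and no integer occurs more than $3K$ times among the $t_i$.
 Since $w+1\le2W+1\le3W$, the claim implies the first assertion.

 The claim is clear for $t=0$; let $t\ge1$ and use induction.
 By \eqref{eq:inverse} and \eqref{eq:rec}, the matrix $c_t$ is a signed sum of matrices
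 \[
  \frac{T_0^jT_1S}{t^{j+1}},\qquad\frac{T_0^jT_1c_l}{t^{j+1}}\quad(l<t),\qquad
  \frac{T_0^j(\alpha b_l^{\tr})}{t^{j+1}},\quad\frac{T_0^j(a_l\beta^{\tr})}{t^{j+1}}\quad(l\le t),
 \]
 with $j+1\le2K-1$.
 In the first two types, an entry of level $w$ comes from entries of $S$ or $c_l$ of level $w-j-1$.
 Their denominators involve only integers smaller than $t$, and we append $j+1$ copies of $t$.
 In the last two types, it comes from entries of level $w-j$.
 These are integer multiples of coefficients $[z^l]\Li_{\bm{k}}$ with $\wt(\bm{k})\le w-j$.
 Each term of such a coefficient has $\wt(\bm{k})$ factors in its denominator, none repeated more than $K$ times, and again we append $j+1$ copies of $t$.
 The claim follows in every case.

 We turn to the size of $\Delta_n$.
 Each prime $\ell\le\sqrt{3n}$ contributes at most $3W\log(3n)$ to $\log\Delta_n$, for a total of $o(n)$.
 A prime $\ell$ with $\sqrt{3n}<\ell\le3n$ has at most $3n/\ell$ multiples in $[1,3n]$, none divisible by $\ell^2$.
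 Its exponent in $\Delta_n$ is therefore at most $\min\{3W,9Kn/\ell\}$.
 With $y=3Kn/W$, the prime number theorem gives
 \[
  \log\Delta_n\le3W\sum_{\ell\le y}\log\ell+9Kn\sum_{y<\ell\le3n}\frac{\log\ell}{\ell}+o(n)
  =9Kn\biggl(1+\log\frac{W}{K}\biggr)+o(n).\qedhere
 \]
\end{proof}

\subsection{The rank of \texorpdfstring{$G_n(R,S)$ over $\Q$}{G\_n(R,S) over Q}}
The next bound holds with a threshold for $n$ that does not depend on $R$ and $S$.
This matters because we shall choose $R$ and $S$ after $n$.

\begin{prop}\label{prop:rank}
 If $S_{\emptyset,\emptyset}\ne0$ and $n>(2N+1)^2$, then
 \[
  \rank G_n(R,S)\ge(N-3)n.
 \]
\end{prop}

We prepare for the proof by turning \eqref{eq:rec} into a differential equation.
Put $C=\sum_{t\ge0}c_tz^t$ and
\[
 F_0=\alpha e_{\emptyset}^{\tr}+e_{\emptyset}\beta^{\tr}-T_0R,\qquad F_1=T_1S.
\]
Then
\begin{equation}\label{eq:C}
 C'=\frac{T_0C+F_0}{z}+\frac{T_1C+F_1}{1-z}-\frac{\alpha M^{\tr}+L\beta^{\tr}}{z(1-z)}.
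\end{equation}
Indeed, after multiplication by $z$, the coefficients of $z^t$ agree by \eqref{eq:rec} for $t\ge1$, and by the definition of $F_0$ for $t=0$.

Let $\E=\Q^U\oplus\Q^V\oplus\Q$, and define endomorphisms $J_0,J_1$ of $\E$ by
\[
 J_i(P,Q,q)=(F_iQ-A_iP,\;B_i^{\tr}Q,\;-\beta^{\tr}Q).
\]
List the basis vectors of $\Q^V$ by decreasing weight, then those of $\Q^U$ by increasing weight, and finally that of $\Q$.
In this order, both $J_i$ are \emph{strictly triangular}: they send each basis vector into the span of the later ones.
On $\E\otimes\Q(z)$, consider the operator
\[
 \nabla=z(1-z)\frac{d}{dz}+(1-z)J_0+zJ_1.
\]
For $f=(P,Q,q)\in\E\otimes\Q[z]$, put
\[
 \varphi(f)=P+CQ+qL\in\Q[[z]]^U,\qquad\psi(f)=M^{\tr}Q\in\Q[[z]].
\]
Substituting \eqref{eq:ode} and \eqref{eq:C} into the derivatives of these expressions, we obtain
\begin{equation}\label{eq:nabla}
 \begin{aligned}
  \varphi(\nabla f)&=z(1-z)\varphi(f)'-((1-z)A_0+zA_1)\varphi(f)+\psi(f)\alpha,\\
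  \psi(\nabla f)&=z(1-z)\psi(f)'.
 \end{aligned}
\end{equation}

The following lemma is a standard property of unipotent differential systems.
\begin{lem}\label{lem:constant}
 Every $\nabla$-stable $\Q(z)$-subspace $\mathcal{F}$ of $\E\otimes\Q(z)$ has the form $E\otimes\Q(z)$, where $E$ is a subspace of $\E$ stable under $J_0$ and $J_1$.
\end{lem}

\begin{proof}
 We prove this for any finite-dimensional space with two simultaneously strictly triangular endomorphisms, by induction on its dimension.
 We may assume that $\mathcal{F}\ne0$.
 Choose a nonzero $f\in\mathcal{F}$ whose first nonzero coordinate comes as late as possible, and scale $f$ so that this coordinate is $1$.
 This coordinate and all earlier ones vanish in $\nabla f\in\mathcal{F}$.
 Hence $\nabla f=0$, that is,
 \[
  f'=-\frac{J_0f}{z}-\frac{J_1f}{1-z}.
 \]
 If the coordinates of $f$ before the $l$-th are constant, then so are the $l$-th coordinates of $J_0f$ and $J_1f$.
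 These two constants vanish, because the derivative of a rational function has no residues.
 The $l$-th coordinate of $f$ is then constant as well.
 Thus $f\in\E$ and $J_0f=J_1f=0$.
 Now apply the induction hypothesis to the image of $\mathcal{F}$ in $(\E/\Q f)\otimes\Q(z)$, and take preimages.
\end{proof}

\begin{lem}\label{lem:root}
 Suppose that $S_{\emptyset,\emptyset}\ne0$.
 Let $E\subset\E$ be a subspace that is stable under $J_0$ and $J_1$ and contains some $(P,Q,q)$ with $Q\ne0$.
 Then $(e_{\bm{u}},0,0)\in E$ for every nonempty $\bm{u}\in U$.
\end{lem}

\begin{proof}
 For nonempty $\bm{v}\in V$, one of $B_0^{\tr}$ and $B_1^{\tr}$ sends $e_{\bm{v}}$ to the basis vector of its parent and the other sends it to zero; both annihilate $e_{\emptyset}$.
 Take $\bm{v}$ of maximal weight with $Q_{\bm{v}}\ne0$.
 The product of $\wt(\bm{v})$ of these operators that sends $e_{\bm{v}}$ to $e_{\emptyset}$ annihilates all other basis vectors of weight at most $\wt(\bm{v})$.
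 Applying the corresponding product of $J_0$ and $J_1$ and rescaling, we may assume that $Q=e_{\emptyset}$.

 Since $B_0^{\tr}e_{\emptyset}=0$ and $\beta^{\tr}e_{\emptyset}=0$, we have $J_0(P,e_{\emptyset},q)=(x,0,0)$, where
 \[
  x=F_0e_{\emptyset}-A_0P=A_1Se_{\emptyset}-A_0(Re_{\emptyset}+P).
 \]
 Thus $x$ equals $S_{\emptyset,\emptyset}e_{(1)}$ plus terms of weight at least $2$.
 The operator $J_i$ acts on the summand $\Q^U$ as $-A_i$.
 For each nonempty $\bm{u}\in U$, some product of $A_0$ and $A_1$ sends $e_{(1)}$ to $e_{\bm{u}}$,
 and so sends $x$ to $S_{\emptyset,\emptyset}e_{\bm{u}}$ plus terms of larger weight.
 The lemma follows by descending induction on $\wt(\bm{u})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
 Identify the kernel of $G_n(R,S)$ with the space of $Q\in\Q[z]^V$ of degree less than $n$ such that $CQ$ has no terms of degrees $n,\dots,3n-1$.
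 Suppose that the rank is less than $(N-3)n$.
 Then this space has dimension greater than $3n$, so it contains some $Q\ne0$ with $M^{\tr}Q\equiv0\pmod{z^{3n}}$.
 Let $-P$ be the part of $CQ$ of degree less than $n$, and put $f_j=\nabla^j(P,Q,0)$ for $j\ge0$.
 Then $f_j$ is a polynomial vector of degree less than $n+j$, and \eqref{eq:nabla} shows inductively that
 \begin{equation}\label{eq:vanish}
  \varphi(f_j)\equiv0,\qquad\psi(f_j)\equiv0\pmod{z^{3n}}.
 \end{equation}

 The $\Q(z)$-span of the $f_j$ is $\nabla$-stable, so it equals $E\otimes\Q(z)$ for a subspace $E$ as in Lemma~\ref{lem:constant}.
 Let $s=\dim E\le2N+1$.
 The vectors $f_0,\dots,f_{s-1}$ are linearly independent over $\Q(z)$,
 since once some $f_j$ lies in the span of its predecessors, that span is $\nabla$-stable.
 As $Q\ne0$, Lemma~\ref{lem:root} applies.
 Choose a basis of $E$ that begins with the $N-1$ vectors $(e_{\bm{u}},0,0)$ with $\bm{u}\ne\emptyset$,
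 and let $\Pi$ be the $s\times s$ matrix whose columns are the coordinates of $f_0,\dots,f_{s-1}$ in this basis.
 Then $\det\Pi$ is a nonzero polynomial of degree at most $sn+s^2$.

 In the same basis, the map $f\mapsto(\varphi(f)_{\bm{u}})_{\bm{u}\ne\emptyset}$ has a matrix of the form $(1\;\;\Phi)$,
 where $1$ is the identity matrix of size $N-1$ and $\Phi$ has entries in $\Q[[z]]$.
 By \eqref{eq:vanish}, the first $N-1$ rows of
 \[
  \begin{pmatrix}1&\Phi\\0&1\end{pmatrix}\Pi
 \]
 are divisible by $z^{3n}$.
 Hence $z^{3n(N-1)}$ divides $\det\Pi$, and so
 \[
  3n(N-1)\le(2N+1)n+(2N+1)^2.
 \]
 This says that $(N-4)n\le(2N+1)^2$, contrary to $N\ge5$ and $n>(2N+1)^2$.
\end{proof}

\subsection{Estimation of a minor of \texorpdfstring{$G_n(R,S)$}{G\_n(R,S)}}
We now choose small integer matrices $R$ and $S$ that are proportional to $R_p$ and $S_p$ modulo many primes at once,
and compare the size of a nonzero minor with its divisibility.

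\begin{proof}[Proof of Theorem~\ref{thm:tree}]
 Write $\delta=\delta(\PP)$, and let $d$ be the dimension in question.
 The space contains $\zeta_{\PP}(\emptyset)=1$, so it has a basis $\theta_1,\dots,\theta_d$ with $\theta_1=1$.
 Represent each $\theta_i$ by a sequence of integers $(\theta_{i,p})_{p\in\PP}$, with $\theta_{1,p}=1$.
 By \eqref{eq:joins}, there are a positive integer $g$ and integer matrices $R^{(i)},S^{(i)}$ such that
 \begin{equation}\label{eq:basis}
  gR_p\equiv\sum_{i=1}^{d}\theta_{i,p}R^{(i)},\qquad gS_p\equiv\sum_{i=1}^{d}\theta_{i,p}S^{(i)}\pmod p
 \end{equation}
 for all large $p\in\PP$.
 Since $(S_p)_{\emptyset,\emptyset}=1$, the $(\emptyset,\emptyset)$ entry of $S^{(i)}$ is $g$ for $i=1$ and $0$ for $i\ge2$.
 These data are fixed from now on.

 Put $\tau=(N-3)/(2d)-1$.
 It suffices to prove that
 \begin{equation}\label{eq:goal}
  \delta\tau-3\le18\sigma d,
 \end{equation}
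 for then $\delta(N-3)/(2d)\le18\sigma d+4\le22\sigma d$, which is the required bound.
 We may assume that $\delta\tau>3$.
 For $n\ge1$, let $\Lambda$ be the product of the primes $p\in\PP$ with $3n<p\le\tau n$.
 By the definition of $\delta$ and the prime number theorem, we have
 \begin{equation}\label{eq:primes}
  \log\Lambda\ge(\delta\tau-3-o(1))n
 \end{equation}
 as $n$ tends to infinity along a suitable sequence.
 Take $n$ in this sequence so large that $n>(2N+1)^2$, that $\Lambda>1$, and that \eqref{eq:basis} holds for all $p\mid\Lambda$.

 The vectors $\xi\in\Z^d$ such that $\xi_i\equiv\theta_{i,p}\xi_1\pmod p$ for all $i$ and all $p\mid\Lambda$ form a lattice of index $\Lambda^{d-1}$.
 By Minkowski's theorem, it contains a vector $\xi\ne0$ with $|\xi_i|\le\Lambda^{1-1/d}$ for all $i$.
 We have $\xi_1\ne0$, since otherwise every $\xi_i$ would be a multiple of $\Lambda$ of absolute value less than $\Lambda$.
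 Put
 \[
  R=\sum_{i=1}^{d}\xi_iR^{(i)},\qquad S=\sum_{i=1}^{d}\xi_iS^{(i)}.
 \]
 These integer matrices have entries of size $O(\Lambda^{1-1/d})$, and $S_{\emptyset,\emptyset}=g\xi_1\ne0$.
 By Proposition~\ref{prop:rank} and Lemma~\ref{lem:denominator},
 the integer matrix $\Delta_nG_n(R,S)$ has a nonsingular square submatrix $\Gamma$ of size $D=(N-3)n$.

 Let $p\mid\Lambda$.
 By \eqref{eq:basis} and linearity, $G_n(R,S)\equiv g\xi_1G_n(R_p,S_p)\pmod p$.
 Lemma~\ref{lem:modp} shows that the rank of $\Gamma$ modulo $p$ is at most
 \[
  p+n\le(\tau+1)n=\frac{D}{2d}.
 \]
 The exponent of $p$ in $\det\Gamma$ is therefore at least $D-D/(2d)$.
 On the other hand, Lemma~\ref{lem:size} bounds the entries of $\Gamma$ by $\gamma\Delta_n\Lambda^{1-1/d}$, where $\gamma$ does not depend on $n$.
 Hence
 \[
  \Lambda^{D(1-1/(2d))}\le\lvert\det\Gamma\rvert\le\bigl(D\gamma\Delta_n\Lambda^{1-1/d}\bigr)^D.
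 \]
 Taking logarithms and using Lemma~\ref{lem:denominator}, we obtain
 \[
  \frac{\log\Lambda}{2d}\le\log\Delta_n+\log(D\gamma)\le(9\sigma+o(1))n.
 \]
 Together with \eqref{eq:primes}, this gives \eqref{eq:goal} as $n\to\infty$.
\end{proof}

\end{document}
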